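\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{proposition}{Proposition}
\def\q{{\bf q}}
\def\f{{\bf f}}
\def\F{{\bf F}}
\def\n{{\bf n}}
\def\HH{{\bf H}}
\DeclareMathOperator{\Hess}{Hess}

\title[Limit sets of singular solutions]{Limit sets of singular solutions of the $n$-body problem in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine where the bodies can go when a solution of the gravitational $n$-body problem in hyperbolic space breaks down in finite time. For any number of bodies, any masses, and any dimension, either the bodies converge to a collision configuration, or the motion accumulates at exactly $k$ points of the sphere at infinity, with $2\le k\le n-2$, and stays within a bounded distance of $k$ geodesic rays. In the hyperbolic plane there is no other restriction: every set of $k$ ideal points, $2\le k\le n-2$, occurs for an open set of masses. The main tool is an approximate center-of-mass theorem whose error does not depend on the velocities.
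\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A solution of the $n$-body problem can cease to exist without a collision, by sending bodies to infinity in finite time. In hyperbolic space infinity is a sphere, and one can ask which of its subsets such a solution reaches. The goal of this paper is to answer this question completely in dimension two, and to give the sharp bounds on the size of the subset in every dimension.

\subsection{History of the problem}

In Euclidean space, Painlev\'e showed that three bodies have only collision singularities and conjectured that more bodies have others, called pseudocollisions, \cite{Pai}. Von Zeipel proved that a pseudocollision is unbounded, \cite{Zei}, \cite{McG}. Mather and McGehee found unbounded singular solutions on the line, with regularized binary collisions, \cite{MM}. True pseudocollisions were constructed by Xia, \cite{Xia}, and Gerver, \cite{Ger1}, and for four bodies by Xue, \cite{Xue}, and Gerver, Huang, and Xue, \cite{GHX}. Much less is known about the shape of an arbitrary pseudocollision. Saari analyzed the case of four bodies, \cite{Saa}, and Quaschner recently treated subsystems of at most four particles, \cite{Qua}.

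The $n$-body problem in spaces of constant curvature was formulated by Diacu, P\'erez-Chavela, and Santoprete, \cite{DPS}. They left the nature of its singularities open and identified the obstacle: the integrals of the center of mass do not exist. Diacu extended Painlev\'e's criterion for a singularity to these spaces and suggested that pseudocollisions may occur for negative curvature, \cite{Dia}.

\subsection{Our approach}

In Euclidean space, the internal forces of a group of bodies do not accelerate its center of mass. In a curved space they do, by amounts that grow with the internal kinetic energy, on which there is no bound near a singularity. We show that the net displacement they cause is nevertheless small, uniformly in the velocities. The proof adapts convex functions to the clusters of bodies at all scales, an idea that Graf and Yafaev introduced in many-body scattering theory, \cite{Graf}, \cite{Yaf}. Negative curvature then does the rest: neighborhoods of distinct ideal points can be separated by half-spaces, and a half-space that has been entered deeply cannot be emptied quickly.

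For the converse we use a light messenger that draws energy from a planet orbiting a heavy body. This scheme, and the use of two small masses, come from Gerver's model, \cite{Ger2}, \cite{Xue}; a messenger running around a polygon appears in \cite{Ger1}. Our messenger is much lighter than the planet, so each encounter is a weak kick, and we replace Gerver's two-step cycle by an averaged control problem. The orbit is found by topological shooting in the manner of Wa\.zewski, \cite{Waz}. The argument needs neither derivative estimates along the orbit nor numerical work.

\section{Summary of results}

\subsection{The center of mass}

After recalling the equations of motion in Section 3, we prove in Section 4 a substitute for the missing integrals. Theorem \ref{com} states that while a group of bodies stays in a ball of radius $r$, its center of mass obeys Newton's second law up to an error $O(r^3)$ in the position and an error in the force that is independent of the velocities.

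\subsection{Singularities}

Section 5 contains our main result, Theorem \ref{main}, which holds for all $n$, all masses, and all dimensions. A bounded singular solution ends in a collision, so von Zeipel's theorem survives in hyperbolic space. An unbounded one has a finite limit set at infinity, with at least $2$ and at most $n-2$ points, and each of these points permanently holds a body near it. In particular, the directions of escape cannot keep turning or fill a continuum, however complicated the encounters between bodies may be.

\subsection{Prescribed limit sets}

Theorem \ref{converse} of Section 6 shows that in the plane every set allowed by Theorem \ref{main} occurs. Together, the two theorems give the following classification.

\medskip
\noindent{\it A subset of the ideal circle of $\HH^2$ is the limit set of a pseudocollision of some system of $n$ bodies if and only if it has at least $2$ and at most $n-2$ points.}
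\medskip

Since $\HH^2$ is an invariant set of the problem in higher dimensions, the bounds are sharp there too. Theorem \ref{converse} requires two of the masses to be small. We do not decide which limit sets occur for other masses, or whether singular solutions have measure zero.

\section{Equations of motion}

\subsection{The Weierstrass model}

We normalize the curvature to $-1$ and take for $\HH^\nu$, $\nu\ge2$, the upper sheet of $\q\boxdot\q=-1$, where $\boxdot$ is the Lorentz product of ${\bf R}^{\nu+1}$. The distance $d_{ij}$ between two bodies satisfies $\cosh d_{ij}=-\q_i\boxdot\q_j$. The equations of motion of \cite{DPS} are
\begin{equation}\label{eq}
m_i\ddot\q_i=\sum_{j\ne i}\F_{ij}+m_i|\dot\q_i|^2\q_i,\qquad
\F_{ij}=m_im_j\,\frac{\q_j-\cosh d_{ij}\,\q_i}{\sinh^3d_{ij}}.
\end{equation}
The force $\F_{ij}$ points towards $\q_j$ and has length $m_im_j/\sinh^2d_{ij}$. The energy $\frac12\sum m_i|\dot\q_i|^2-\sum_{i<j}m_im_j\coth d_{ij}$ is constant. Given a set $S$ of bodies, $\f_i=\sum_{j\notin S}\F_{ij}$ denotes the external force on $i\in S$. Vectors at nearby points are compared by parallel transport.

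We use the following standard facts, in which $ds^2$ is the metric.
\begin{itemize}
\item A linear function $u\boxdot\q$ has Hessian $(u\boxdot\q)\,ds^2$.
\item The signed distance $\sigma$ from a hyperplane has Hessian $\tanh\sigma\,(ds^2-d\sigma^2)$.
\item A Busemann function $b$ of an ideal point $\xi$, which tends to $-\infty$ along rays to $\xi$, has Hessian $ds^2-db^2$.
\item Let $\zeta$ be the distance from a geodesic ending at $\xi$, and let $x$ be the arclength of the foot point, increasing away from $\xi$. Then $\Hess x=O(\zeta)$ and $b=x+\log\cosh\zeta+{\rm constant}$.
\end{itemize}

\subsection{Singular solutions}

A solution is singular if its maximal interval of existence is $[0,t^*)$ with $t^*<\infty$. In this case
\begin{equation}\label{pain}
\min_{i<j}d_{ij}(t)\to0\quad{\rm as}\quad t\to t^*,
\end{equation}
see \cite{Dia}. Indeed, a lower bound for the distances at some instant bounds the speeds through the energy, and hence bounds from below the remaining time of existence. The singularity is a {\it collision} if all $\q_i(t)$ converge in $\HH^\nu$, and a {\it pseudocollision} otherwise.

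\begin{definition}
The limit set $\Lambda$ of a singular solution is the set of ideal points that are limits of sequences $\q_i(t_j)$ with $t_j\to t^*$.
\end{definition}

\section{The center of mass}

In this section $J$ is a compact interval on which the solution exists. Constants depend on the masses, but not on $J$ or on the solution.

\subsection{Approximate convexity}

\begin{definition}
For continuous functions $\varphi$ and $\chi$ on $J$, we say that $\varphi''\ge\chi$ up to $\epsilon$ if there is a continuous $g$ with $|\varphi-g|\le\epsilon$ and $g''\ge\chi$ in the sense of distributions.
\end{definition}

If $\varphi''\ge-C$ up to $\epsilon$ and $t_1=(1-\alpha)t_0+\alpha t_2$ with $0<\alpha<1$, then
\begin{equation}\label{three}
\varphi(t_1)\le(1-\alpha)\varphi(t_0)+\alpha\varphi(t_2)+2\epsilon+C(t_2-t_0)^2.
\end{equation}
The property can be checked locally, as follows.

\begin{lemma}\label{patch}
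Assume that every interior point $t_0$ of $J$ is interior to a closed interval $J_0\subset J$ on which there is a function $\psi$ such that, for some $\gamma\in(0,\epsilon]$,

(i) $\psi''\ge\chi$ up to $\gamma$;

(ii) $\psi\le\varphi+\gamma$ on $J_0$, and $\psi(t_0)\ge\varphi(t_0)-\gamma$;

(iii) $\psi\le\varphi-5\gamma$ at the endpoints of $J_0$ that are interior to $J$.

\noindent Then $\varphi''\ge\chi$ up to $4\epsilon$ on $J$.
\end{lemma}

\begin{proof}
Subtracting a second primitive of $\chi$, we may take $\chi=0$. By adding a constant to the convex approximation of $\psi$, we get a convex $g$ on $J_0$ with $g(t_0)=\varphi(t_0)$, $g\le\varphi+4\epsilon$, and $g<\varphi$ at the endpoints in (iii).

Let $l$ be the affine function that agrees with $\varphi$ at the ends of an interval $J_1\subset J$, and suppose that $\varphi-l$ has a positive maximum on $J_1$ at $t_0$. At some endpoint $t$ of $J_0\cap J_1$ we have $(g-l)(t)\ge(\varphi-l)(t_0)$. If $t$ were interior to $J_1$, then $\varphi(t)>g(t)$ would contradict maximality. So $l(t)=\varphi(t)$, and the maximum is at most $4\epsilon$. Thus $\varphi$ lies within $4\epsilon$ of its convex envelope.
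\end{proof}

We also need a way to form clusters. Given at most $n$ points of a metric space, $\theta\in(0,1)$, and $\delta_0>0$, one of the numbers $\delta=(\theta/10)^l\delta_0$, $0\le l\le n^2$, is such that no mutual distance lies in $(\theta\delta,10\delta)$. The points then split into {\it clusters at scale $\delta$}, of diameters at most $\theta\delta$ and at mutual distances at least $10\delta$.

\subsection{The center-of-mass theorem}

\begin{theorem}\label{com}
There are $r_0,C>0$ with the following property. If the bodies of a set $S$ stay during $J$ in the ball of center $o$ and radius $r\le r_0$, and if $u$ is tangent at $o$ with $|u|\le1$, then
$$
\Big(\sum_{i\in S}m_i\,u\boxdot\q_i\Big)''\ge\sum_{i\in S}u\boxdot\f_i-C\Big(1+r^2\sum_{i\in S}|\f_i|\Big)\quad{\rm up\ to}\ Cr^3.
$$
\end{theorem}

Replacing $u$ by $-u$ gives the opposite inequality. We prove the theorem by induction on the size of $S$, with the help of the next lemma. Once the theorem is proved, hypothesis (c) can be dropped.

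\begin{lemma}\label{convex}
Let $A\ge1$, $\epsilon>0$, $0<r\le1$, and let $\Psi$ be a function of the positions of the bodies of $S$. Assume that for each $t\in J$ there is a $\rho\in(0,r]$ such that

(a) $\Psi$ is smooth and $\rho/A\le\Hess\Psi\le Ar$ at all configurations in which each body is within $\rho/A$ of $\q_i(t)$;

(b) the vectors $u_i(t)=m_i^{-1}\nabla_i\Psi(\q(t))$ satisfy $|u_i|\le A$, and $|u_i-u_j|\le A\rho\,d_{ij}$ whenever $d_{ij}\le1$;

(c) Theorem \ref{com} holds for the subsets of $S$ whose diameter at time $t$ is less than $\rho/A$.

\noindent Then, with $C$ depending only on $A$, $\epsilon$, and the masses,
$$
\Psi(\q)''\ge\sum_{i\in S}u_i\boxdot\f_i-C\Big(1+r^2\sum_{i\in S}|\f_i|\Big)\quad{\rm up\ to}\ \epsilon r^3.
$$
\end{lemma}

\begin{proof}
Fix $t_0$ and the corresponding $\rho$. Form clusters at time $t_0$ with $\delta_0=\theta\rho$, where $\theta$ is small and depends only on $A$, $\epsilon$, and the masses. Their scale satisfies $c\rho\le\delta\le\theta\rho$. In each cluster $G$ choose one body, and let $o_G$ and $u_G$ be its position and its vector $u_i$ at $t_0$. Let $J_0$ be the largest interval around $t_0$ on which all bodies of $S$ stay within $\delta$ of their positions at $t_0$. Put $\varphi(t)=\Psi(\q(t))$ and
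$$
\psi(t)=\varphi(t_0)+\sum_G\sum_{i\in G}m_i\,u_G\boxdot(\q_i(t)-\q_i(t_0)).
$$
By (b), the function $\Psi-\sum_G\sum_{i\in G} m_iu_G\boxdot\q_i$ has gradient $O(\rho\theta\delta)$ at $\q(t_0)$. By (a), its Hessian is at least $\rho/A-O(\delta)\ge\rho/(2A)$ in the region considered. So, if $D$ is the distance from $\q(t_0)$ to $\q(t)$,
$$
\varphi-\psi\ge\rho D^2/(4A)-O(\rho\theta\delta^2).
$$
For small $\theta$, conditions (ii) and (iii) of Lemma \ref{patch} hold with $\gamma=\rho\delta^2/(24A)\le\epsilon r^3/4$.

Apply Theorem \ref{com} to each $G$, with radius $2\delta$. The position error $O(\delta^3)$ is less than $\gamma$. The forces between different clusters are $O(\delta^{-2})$, so they add $O(1)$ to the error in the force. They also contribute the terms $u_G\boxdot\F_{ij}+u_{G'}\boxdot\F_{ji}$, with $i\in G$ and $j\in G'$. Let $d=d(o_G,o_{G'})\ge10\delta$. If $d>1$, such a term is bounded. If $d\le1$, the gradients of the two linear functions at $\q_i$ and $\q_j$ differ by $O(\rho d)$, so the term is $O(\rho/d)=O(1)$. Finally, (a) and (b) give $u_G\boxdot\f_i=u_i(t)\boxdot\f_i+O(r^2|\f_i|)$. This proves condition (i), and Lemma \ref{patch} applies.
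\end{proof}

\begin{proof}[Proof of Theorem \ref{com}]
For a single body, add $2rm_i(\cosh d(\q_i,o)-1)=O(r^3)$ to $m_iu\boxdot\q_i$ and differentiate twice. The terms containing $|\dot\q_i|^2$ have a nonnegative sum, and the claim follows.

Let now $S$ have at least two bodies, and assume the theorem for its proper subsets. Put
$$
m_S=\sum m_i,\quad M=\sum m_i\q_i,\quad |M|=(-M\boxdot M)^{1/2},\quad B=M/|M|,
$$
$$
I=|M|-m_S=\sum m_i(\cosh d(\q_i,B)-1).
$$
The number $\rho=I^{1/2}$ is comparable to the diameter of $S$. With constants $A_1,A_2$ to be chosen, define
$$
\Psi=m_S\,u\boxdot B+A_1r(\cosh d(B,o)-1)+A_2I^{3/2}.
$$
Then $\Psi-u\boxdot M=O(r^3)$.

To estimate the Hessian, move the bodies along geodesics with velocities $v_i$, so that $M'=\sum m_iv_i$ and $M''=\sum m_i|v_i|^2\q_i$. Let $v_i^\perp$ be the projection of $v_i$ on the tangent space at $B$, and put $|v|^2=\sum m_i|v_i|^2$ and $w^2=\sum m_i|v_i^\perp-B'|^2$. Then $|v|^2$ is comparable to $w^2+|B'|^2$. Differentiating $M=|M|B$ twice, we find
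$$
I'=O(\rho|v|),\qquad I''=\sum m_i|v_i|^2\cosh d(\q_i,B)-|M||B'|^2=w^2+O(\rho^2|v|^2),
$$
and the covariant acceleration of $B$ is $O(\rho|v|^2)$. Hence
$$
\Psi''\ge(A_1-C)r|B'|^2+(A_2-C)\rho w^2-C(A_1+A_2)r^2\rho|v|^2.
$$
Choose $A_1,A_2$ large and then $r_0$ small. We obtain $c\rho|v|^2\le\Psi''\le Cr|v|^2$.

Since $\Psi$ depends only on $M$, the vector $u_i$ is the projection at $\q_i$ of one ambient vector $U$, the Lorentz gradient of $\Psi$ with respect to $M$. Direct differentiation gives $U\boxdot B=O(\rho)$ and $U=u+O(r)B+O(r^2)$. The first relation shows that the linear function $U\boxdot\q$, and hence its Hessian, is $O(\rho)$ on the convex hull of $S$. So $|u_i-u_j|\le C\rho d_{ij}$. The second shows that $u_i\boxdot\f_i=u\boxdot\f_i+O(r^2|\f_i|)$.

Thus Lemma \ref{convex} applies, with a constant multiple of $r$ in place of $r$. For large $A$, its hypothesis (c) concerns only proper subsets of $S$. The lemma gives the assertion for $S$.
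\end{proof}

Taking $\rho=r=1$ in Lemma \ref{convex}, we obtain the following statement.

\begin{cor}\label{strict}
Assume that $|\f_i|\le A$ for $i\in S$, and that $f$ is smooth with $|\nabla f|\le A$ and $1/A\le\Hess f\le A$ within distance $1$ of the paths of $S$. Then, for each $\epsilon>0$, $(\sum_Sm_if(\q_i))''\ge-C(A,\epsilon)$ up to $\epsilon$.
\end{cor}

\section{Singularities in $\HH^\nu$}

\subsection{Half-spaces}

We first show that a system cannot make a deep excursion into a half-space and leave it again in a short time, whatever its speeds are.

\begin{proposition}\label{half}
There is a $\tau>0$, depending only on the masses, with the following property. Let $\sigma$ be the signed distance from a hyperplane. If $0<t_2-t_0\le\tau$ and all bodies have $\sigma\le0$ at $t_0$ and at $t_2$, then they have $\sigma<3$ throughout $[t_0,t_2]$.
\end{proposition}

\begin{proof}
Suppose that the largest value $\sigma^*$ reached by a body is at least $3$. Let $N(w)$ be the largest number of bodies that satisfy $\sigma\ge\sigma^*-w$ at the same instant. Put $m_0=\min m_i$ and $\Gamma=6\sum m_i/m_0$. As $N$ is monotone with values in $\{1,\dots,n\}$, we have $N(w)=N(w/\Gamma)$ for some $w\in\{1,\Gamma^{-1},\dots,\Gamma^{1-n}\}$.

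Let $S$ be a set of $N(w)$ bodies that satisfy $\sigma\ge\sigma^*-w/\Gamma$ at an instant $t_1$. Let $J\subset(t_0,t_2)$ be the largest interval around $t_1$ on which they all satisfy $\sigma\ge\sigma^*-w/2$. During $J$ the other bodies have $\sigma<\sigma^*-w$, so the external forces on $S$ are bounded in terms of the masses.

Corollary \ref{strict} applies to $f=e^{\sigma-\sigma^*}$. The function $\varphi=\sum_Sm_if(\q_i)$ is at least $m_S-m_0w/6$ at $t_1$, and at most $m_S-m_0w/3$ at both ends of $J$. With $\epsilon=m_0w/24$, this contradicts \eqref{three} if $\tau$ is small.
\end{proof}

\subsection{Escape towards one point}

The next result says that a group of bodies cannot propel itself to an ideal point in finite time. Corollary \ref{strict} is not enough here, because a Busemann function is not strictly convex.

\begin{proposition}\label{one}
Let $b$ be a Busemann function. Assume that, for $t$ close to $t^*<\infty$, the external forces on $S$ are bounded and $b(\q_i)$ is bounded above for $i\in S$. Then $b(\q_i)$ is also bounded below for $i\in S$.
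\end{proposition}

\begin{proof}
For large $L$, put $\eta=1/L$, $f=Le^{b/L}$, and $\varphi=\sum_Sm_if(\q_i)$. We claim that, on any interval on which the external forces obey the given bound and $|b(\q_i)|\le L$,
\begin{equation}\label{CL}
\varphi''\ge-CL\quad{\rm up\ to}\ 1,
\end{equation}
with $C$ independent of $L$.

Let $d_\eta\le d$ be the distance of the metric $\eta\,db^2+(ds^2-db^2)$. At a time $t_0$, form clusters for $d_\eta$ with $\delta_0=\theta\eta$, where $\theta$ is a small constant. In each cluster $G$ choose the position $o_G$ of one body. Take the coordinates $x,\zeta$ of Section 3.1 for the geodesic through $o_G$, with $x(o_G)=0$. Let $J_0$ be the largest interval around $t_0$ on which $d_\eta(\q_i,o_G)\le\delta$ for all $G$ and all $i\in G$.

On the set $d_\eta(\cdot,o_G)\le2\delta$ we have $\zeta=O(\delta)$ and $|x|\le1$, and $d_\eta(\cdot,o_G)^2$ is comparable to $\eta x^2+\zeta^2$. With $\beta=e^{\eta b(o_G)}\in[1/e,e]$, the formula for $b$ shows that $f-f(o_G)-\beta x$ is comparable to the same quantity. Define
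$$
f_G=f(o_G)+\beta x+A_3\,\delta\, d(\cdot,o_G)^2,
$$
with $A_3$ so large that $\Hess f_G$ is comparable to $\delta$ where $\zeta=O(\delta)$ and $|x|\le1$. For small $\theta$, the difference $f-f_G$ is still comparable to $d_\eta(\cdot,o_G)^2$, and $\nabla f-\nabla f_G=O(\delta)$. So $\psi=\sum_G\sum_{i\in G}m_if_G(\q_i)$ satisfies (ii) and (iii) of Lemma \ref{patch} with $\gamma$ a constant multiple of $\delta^2$.

Apply Lemma \ref{convex} to each $G$, with $\rho=r=\delta$. The position error is $O(\delta^3)$, and the error in the force is bounded. Two bodies of different clusters are at a distance $d\ge8\delta$. If $d\le1$, their attraction contributes $O((d+\delta)/d^2)=O(L)$, and otherwise it contributes $O(1)$. Thus (i) holds with $\chi=-CL$, and \eqref{CL} follows.

Suppose now that $b$ is not bounded below on the paths of $S$. Fix $t_0=t^*-2\tau$ and $t_1=t^*-\tau$, with $\tau$ small. For large $L$, let $t_2>t_1$ be the first time at which $\min_S b(\q_i)=-L$. As $L\to\infty$, both $\varphi(t_0)$ and $\varphi(t_1)$ equal $m_SL+O(1)$, whereas $\varphi(t_2)\le m_SL-m_0(1-e^{-1})L+O(1)$. In \eqref{three} we have $\alpha\ge1/2$, so $m_0(1-e^{-1})L/2\le4CL\tau^2+O(1)$. This is false for small $\tau$ and large $L$.
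\end{proof}

\subsection{The limit set}

We can now describe all singular solutions.

\begin{theorem}\label{main}
Consider a singular solution of the $n$-body problem in $\HH^\nu$, with arbitrary masses. Then either it ends in a collision, or its limit set consists of $k$ points $\xi_1,\dots,\xi_k$ with
$$2\le k\le n-2.$$
In the latter case, all bodies stay within a bounded distance of $k$ geodesic rays ending at these points, and every neighborhood of each $\xi_l$ contains a body at all times close enough to $t^*$.
\end{theorem}

\begin{proof}
Assume first that $\Lambda$ is empty, so that the motion is bounded. Corollary \ref{strict} applies to all the bodies and to any smooth $f$ with positive definite Hessian. By \eqref{three}, with $\epsilon$ arbitrarily small, the bounded function $\sum m_if(\q_i(t))$ has a limit at $t^*$. On a ball, every smooth function is a difference of two such $f$. So the measures $\sum m_i\delta_{\q_i(t)}$ converge weakly. The limit has at most $n$ atoms, and every accumulation point of $\q_i(t)$ is one of them. These accumulation points form a connected set, hence $\q_i(t)$ converges. By \eqref{pain}, the limit configuration contains a collision.

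Assume from now on that $\Lambda$ is not empty, and fix $t_0\ge t^*-\tau$, with $\tau$ as in Proposition \ref{half}. That proposition has the following consequence.

\smallskip
$(*)$ {\it If an open half-space is empty at $t_0$, and some body is at depth $3$ or more in it at $t_1>t_0$, then it contains a body at all times in $[t_1,t^*)$.}
\smallskip

Each $\xi\in\Lambda$ has arbitrarily small neighborhoods bounded by hyperplanes, and $(*)$ applies to them. So they are all eventually occupied. In particular, $\Lambda$ has $k\le n$ points.

Draw the rays from a point $o$ to $\xi_1,\dots,\xi_k$. Suppose that there are positions $p_j$ of bodies whose distance from the union of these rays tends to infinity. We may assume that $p_j\to\xi_1$. Let $r_j=d(o,p_j)$, and let $\vartheta_j\to0$ be the angle at $o$ between $p_j$ and $\xi_1$. Then $\vartheta_je^{r_j}\to\infty$. The half-space that contains $p_j$ at depth $3$, with boundary orthogonal to the segment $op_j$, is seen from $o$ under an angle $O(e^{-r_j})$. So infinitely many of these half-spaces are pairwise disjoint and empty at $t_0$. By $(*)$, more than $n$ of them are eventually occupied at once, which is impossible. Thus the bodies stay in tubes of some radius $D$ around the rays.

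A Busemann function of $\xi_l$ is bounded above on the $l$th tube, and it is not bounded below along the motion. If $k=1$, this contradicts Proposition \ref{one}, applied to all the bodies. So $k\ge2$.

Choose $R$ such that the tubes are at mutual distances at least $1$ outside the ball of center $o$ and radius $R$. Suppose that, from some time on, no body lies in the shell $R\le d(o,\cdot)\le R+1$. Then the set $S$ of bodies in the first tube beyond the shell no longer changes, and its external forces are bounded. This again contradicts Proposition \ref{one}. So there are times arbitrarily close to $t^*$ at which a body lies in the shell. At these times, $k$ further bodies are near $\xi_1,\dots,\xi_k$, and these $k+1$ bodies are far from each other. By \eqref{pain}, there must be at least one more body. Hence $n\ge k+2$.
\end{proof}

\section{Prescribed limit sets in $\HH^2$}

\begin{theorem}\label{converse}
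Let $\Lambda$ consist of $k$ ideal points of $\HH^2$, where $2\le k\le n-2$, and fix $n-2$ masses. If the two remaining masses, $m$ and $\mu$, are such that $m$ and $\mu/m$ are small enough, then the $n$-body problem has a pseudocollision with limit set $\Lambda$.
\end{theorem}

The proof occupies the whole section. Heavy bodies recede towards the points of $\Lambda$, and the mass $\mu$ bounces from one to the next. At the first of them it bounces off an orbiting planet, whose orbit shrinks and supplies the energy.

\subsection{Kicks on a Kepler orbit}

Consider a counterclockwise solution of $\ddot z=-z/|z|^3$ in ${\bf R}^2$, with energy $-\lambda^2/2$. The scaled velocity $w=\dot z/\lambda$ moves on a circle
$$|w|^2-2w\cdot h=1,$$
the hodograph. Its center $h$ determines the shape and orientation of the ellipse. In complex notation, and for $\lambda=1$,
$$w-h=\frac{iz}{|z|\,(z\wedge w)},\qquad |z|=\frac1{1+w\cdot h}.$$
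Differentiating the first relation at fixed $z$ and rescaling, we find that adding $\epsilon\lambda(1,0)$ to $\dot z$ multiplies $\lambda$ by $1-\epsilon w_1+O(\epsilon^2)$ and changes $h$ by $\epsilon F(h,w)+O(\epsilon^2)$, where
\begin{equation}\label{F}
F(h,w)=(1,0)+w_1h+\frac{(w_1-h_1)(w-h)}{1+w\cdot h}.
\end{equation}
We need a schedule of kicks that increases $\lambda$ and preserves $h$.

\begin{lemma}\label{schedule}
There are a vector $h^*$ and points $w^1,\dots,w^P$ on its hodograph, with first coordinates $c_1,\dots,c_P$, such that

(i) $w^j_2$ and both coordinates of $w^j-h^*$ are nonzero;

(ii) $\bar c=-\frac1P\sum c_j>0$;

(iii) the vector field $\sum_jF(h,w^j(h))$ has a hyperbolic saddle at $h^*$, where $w^j(h)$ is the point of the hodograph of $h$ near $w^j$ with first coordinate $c_j$.
\end{lemma}

\begin{proof}
We first allow positive real weights in the sums. Take $h=(12,12)$, whose hodograph has radius $17$. It contains $\pm\omega=\pm(1,-1)/\sqrt2$ and $\omega'=(-3,20)$, which satisfy (i), and
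$$
F(h,\pm\omega)=\tfrac12(291,287)\mp6\sqrt2\,(1,-1),\qquad F(h,\omega')=-\tfrac1{41}(1390,1500).
$$
Give $\omega'$ the weight $41$, and give $\pm\omega$ the positive weights $5\pm65/(12\sqrt2)$. The weighted sum of the vectors $F$ is zero, and that of the first coordinates is $65/12-123<0$. Let $\mathcal A$ be the derivative at $h$ of the weighted vector field.

To fix the sign of the determinant, add two points near the ends $(29,12)$ and $(-5,12)$ of the horizontal diameter. At a point with first coordinate $c$, the number $q=w_2-h_2$ satisfies $q^2=1+h_2^2+2ch_1-c^2$, so $\nabla_hq=(c,h_2)/q$. At the two ends, $\partial F/\partial w_2=(-12,c)/c^2$. Given real $t_1,t_2\ne0$, give the new points the weights $t_1q$ and $t_2q$, choosing in each case the sign of $q$ that makes the weight positive. Since the vectors $F(h,\pm\omega)$ are independent, a small change of their weights keeps the sum equal to zero. As $q\to0$, the derivative tends to
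$$\mathcal A+t_1\mathcal N_{29}+t_2\mathcal N_{-5},\qquad \mathcal N_c=c^{-2}(-12,c)\otimes(c,12).$$
The two rank-one matrices have different images and different kernels. So the determinant is affine in each of $t_1,t_2$, with a nonzero coefficient of $t_1t_2$, and we can make it negative.

The resulting saddle, as well as (i) and (ii), persists when the weights are replaced by nearby rational numbers. Clearing denominators and repeating points completes the proof.
\end{proof}

We extend the schedule periodically in $j$ and write $h-h^*=(h_u,h_s)$ in a basis of unstable and stable eigenvectors.

\subsection{Two estimates}

For two bodies of masses $m',m''$ at distance at most $1$, let $B$ be the point dividing the segment between them in the ratio $m'':m'$. Let $z$ be the tangent vector at $B$ that points from the first to the second and whose length is their distance. Dots on $\dot B$ and $z$ denote covariant derivatives.

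\begin{lemma}\label{pair}
Let $V$ bound the speeds of the two bodies, let $a',a''$ be the accelerations the other bodies give them, and put $E=1+|z|V^2+|z|^2(|a'|+|a''|)$. Then
$$
\ddot B=\frac{m'a'+m''a''}{m'+m''}+O(E),\qquad \ddot z=-\frac{(m'+m'')z}{|z|^3}+a''-a'+O(E).
$$
The Euclidean formulas for the two velocities in terms of $\dot B$ and $\dot z$ hold up to $O(|z|^2V)$.
\end{lemma}

\begin{proof}
Use normal coordinates centered at the position of $B$ at the instant considered. The Christoffel symbols are $O(|z|)$, and $\sinh^{-2}|z|=|z|^{-2}+O(1)$. The variables $B$ and $z$ agree with the Euclidean barycenter and difference up to terms of third order in the positions. The first and second time derivatives of these terms are $O(|z|^2V)$ and $O(E)$.
\end{proof}

\begin{lemma}\label{bend}
Let $y$ be the hyperbolic sine of the signed distance from a geodesic. For a curve with speed $s$ and covariant acceleration $a$, put $y^\pm=y\pm\dot y/s$. While $|y|\le1$,
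$$\dot y^\pm=\pm s\,y^\pm+O(|a|/s).$$
\end{lemma}

\begin{proof}
Since $y$ is a linear function, $\ddot y=s^2y+O(|a|)$. Also, $|\dot s|\le|a|$.
\end{proof}

So $y^+$ grows and $y^-$ decays exponentially with arclength, up to errors bounded by the {\it bending} $\int|a|s^{-1}dt$. If $a$ is bounded and $s$ is large and nearly constant, then $|y^+|$ increases strictly above a level $Cs^{-2}$, and $|y^-|$ decreases above that level.

\subsection{The setting}

Number the points $\xi_1,\dots,\xi_k$ of $\Lambda$ in cyclic order, and call the geodesics $\xi_i\xi_{i+1}$ the {\it sides}. Choose $o$ inside this ideal polygon if $k\ge3$, and on the geodesic $\xi_1\xi_2$ if $k=2$.

One of the fixed masses is the {\it star}, $m$ is the {\it planet}, and $\mu=\delta^2m$ is the {\it messenger}. Rescaling masses and time, we let the star and the planet have total mass $M_1=1$. Their barycenter is the first {\it anchor}. Another $k-1$ bodies, of masses $M_2,\dots,M_k$, are the other anchors. The remaining bodies start at rest, at distance at least $10$ from the polygon and from each other.

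The $i$th anchor moves near the ray $o\xi_i$. Along this ray we use the coordinate $y$ of Lemma \ref{bend} and the arclength $x$ of the foot point, measured from $o$. The anchor has $x=R_i$, speed $s_i$, and variables $y_i^\pm$. We put $R=\sum R_i$. The vector from the star to the planet, read in the orthonormal frame of the coordinates $(x,y)$, defines the osculating elements $\lambda,h,w$. We write $a=\lambda^{-2}$ for the semimajor axis. The messenger has speed $v$, and its variables $y^\pm$ refer to the side it is following. Near an anchor, the side and the ray are exponentially close in $R$.

We choose, in this order, a small $\eta$, a large $N$, small $\delta$ and $m$, and a large initial value $\lambda_0$ of $\lambda$. The constants $c,C$ and those in $O(\cdot)$ are independent of these choices. The symbol $o(1)$ denotes a quantity that the choices made after $\eta$ render as small as we like, and $o(\delta)=\delta\,o(1)$. A quantity is {\it negligible} if it tends to zero as $\lambda_0\to\infty$, uniformly in time. Put
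$$W_0=N^{-1/2},\qquad W=\delta N^{-1/4}.$$

A {\it visit} to the $i$th anchor is the period during which the messenger, near the $i$th ray, has $x\ge R_i-1$. A {\it flight} is the period between two visits. The {\it target} of a visit is the planet if $i=1$, and the anchor otherwise. The {\it arrival} is the instant at which the messenger reaches $x=R_i-10a$, with $a$ taken at the start of the visit. A {\it round} runs from one arrival at the first anchor to the next.

Outside the short scatterings defined below, we will maintain the bounds
\begin{equation}\label{bounds}
\begin{gathered}
|h-h^*|\le C\eta,\qquad c\le\frac{M_is_i}{m\lambda}\le C,\qquad |y_i^\pm|\le2W,\\
cR\le R_i,\qquad R\le C\lambda^{1/2},\qquad R^{-1}\log\lambda\ \ {\rm negligible}.
\end{gathered}
\end{equation}
We take the total energy to be zero. During flights, Lemma \ref{pair} then gives $\mu v^2+\sum M_is_i^2=m(1-m)\lambda^2+O(1)$, so, up to a negligible term,
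\begin{equation}\label{speed}
\Big(\frac{\delta v}\lambda\Big)^2=1-m-m\sum M_i\Big(\frac{s_i}{m\lambda}\Big)^2.
\end{equation}
At arrivals this holds up to $O(\delta^2)$. In particular, $v=(\lambda/\delta)(1+o(1))$.

Collisions between the messenger and a target are regularized for the moment (see Appendix); we exclude them in Section 6.6. We construct decreasing compact sets $X$ of initial conditions, each with an essential system of $k+3$ pairs of faces (see Appendix). There is one pair for each anchor, and one each for the messenger, the phase of the planet, and the shape of its orbit. If $g$ is continuous on $X$, with $g\ge g_0$ on one face of a pair and $g\le-g_0$ on the other, Lemma \ref{essential} allows us to {\it restrict} $X$ to $|g|\le g_0$. The new faces of that pair are the sets $g=\pm g_0$.

Fix $c_0>0$ such that, at the scheduled points $w^j$, the $y$ coordinates of the planet and the star differ by more than $5c_0a$. This is possible by Lemma \ref{schedule}(i). The first set $X$ is a cube of states at an arrival at the first anchor. On it,
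$$\lambda=\lambda_0,\quad R_i=\lambda_0^{1/2},\quad M_is_i=m\lambda_0/\bar c,\quad h_s=0,\quad y^-=y_1^-=0.$$
The anchors $2,\dots,k$ have angular momentum $1$ about $o$, which makes their $y_i^-$ negligible. The $k+3$ coordinates of the cube are
\begin{equation}\label{cube}
|y_i^+|\le W,\quad |y-y_{\rm target}|\le c_0a,\quad |w_1-c_1|\le\eta^2,\quad |h_u|\le\eta,
\end{equation}
with $w$ near $w^1(h)$.

\subsection{Visits and flights}

We follow $X$ through one visit and the next flight, assuming \eqref{bounds}. All the instants used below are transversal crossings, so they depend continuously on the initial condition. Note that a mass $M$ which the messenger passes at distance at least $D$ contributes $O(M/(Dv^2))$ to its bending and to the relative change of its speed.

\smallskip
{\it Arrival.} At the start of a visit, the preceding flight leaves $y^-$ negligible and $|y^+|\le W_0$, with $y^+=\pm W_0$ on the messenger's faces. The bending until the arrival is $O(\delta^2)$. So $\pm y\ge W_0$ on these faces at the arrival, whereas $y_{\rm target}=O(W)$. If $i=1$ and this is the $j$th round, we restrict the phase to $|w_1-c_j|\le\eta^2$ near $w^j(h)$, as explained in Section 6.5. We then restrict $X$ to $|y-y_{\rm target}|\le c_0a$. The first visit starts at this stage, by \eqref{cube}.

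Now $y=O(W)$ and $\dot y/v=y-y^-=o(\delta)$. While the messenger covers a distance $O(a)$, the target moves by $O(\delta a)$. So the messenger stays at least $c_0a$ away from the star.

\smallskip
{\it Scattering.} Let $M$ be the mass of the target, and put $\ell=(M+\mu)/v^2=O(\delta^2a)$, with $v$ taken at the arrival. The scattering begins when $x=x_{\rm target}-N\ell$. Until then the bending is $O(1/N)$. Let $z$ be the vector from the target to the messenger, and let $\beta=z\wedge\dot z/|\dot z|$ be the impact parameter. On the messenger's faces, $\beta$ has opposite signs and $|\beta|\ge c_0a/2$. We restrict $X$ to $|\beta|\le\ell/10$. Then $|z|=N\ell(1+o(1))$, and $\dot z=v((1,0)+O(1/N))$.

The scattering ends when $|z|=2N\ell$. By Lemma \ref{pair}, in the units of length $\ell$ and velocity $v$, it is a Kepler motion perturbed by a force that tends to zero with $\delta$ and $1/\lambda_0$, for fixed $N$. In Levi-Civita variables it is therefore uniformly close to the unperturbed motion, collisions included. By Rutherford's formula, the messenger leaves with speed $v(1+O(1/N))$, at an angle $2\arctan(\beta/\ell)+O(1/N)$ with the negative $x$ direction. On the two faces, this angle is close to $\pm0.2$. We restrict $X$ to $|y^+|\le W_0$, where $y^+$ now refers to the next side.

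\smallskip
{\it Departure.} The messenger again misses the star by at least $c_0a$, and its bending in the rest of the visit is $O(1/N)$. So, at the end of the visit, we can restrict $X$ to $|y^+|\le W_0/2$.

The scattering lasts $O(N\ell/v)$. By Lemma \ref{pair}, the target receives in it the momentum
\begin{equation}\label{kick}
2\mu v\,\big((1,0)+O(W_0)\big).
\end{equation}
In the rest of the visit, the messenger gives the target a total impulse $O(\mu v/N)$, and it gives the star an impulse $O(\mu\delta\lambda)$. Since $\mu v=\delta m\lambda(1+o(1))$, the visit increases $M_is_i$ by $2\delta m\lambda(1+o(1))$ and changes $y_i^\pm$ by $O(\delta W_0)=o(W)$. The other anchors also change their $y^\pm$ by $o(W)$. So we can restrict $X$ to $|y_i^+|\le W/2$ for every $i$.

\smallskip
{\it Flight.} The accelerations of the messenger and the anchors are now bounded. Stop the motion when $|y^+|=W_0$, when some $|y_i^+|=W$, or when the next visit starts, whichever comes first. By Lemma \ref{bend}, the first two conditions are reached transversally.

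Add to each face of the messenger or of an anchor the points stopped with the corresponding value $\pm W_0$ or $\pm W$. Opposite faces stay disjoint, because on the old faces these variables keep their signs and grow. Lemma \ref{essential} then allows us to keep only the points that complete the flight.

Every anchor covers a distance at least $cm\delta R$ in a flight, and this distance is large. So no point of the old faces completes the flight, and the new faces are given by $y^+=\pm W_0$ and $y_i^+=\pm W$. For the same reason, $y^-$ and $y_i^-$ end up negligible. This restores the situation assumed at the start of a visit, and preserves the bound on $y_i^\pm$.

Applying Lemma \ref{bend} forwards to $y^-$ and backwards to $y^+$, we see that the integral of $|y^+|+|y^-|$ with respect to arclength, over a flight, is $O(1)$ for the messenger and $O(W)$ for an anchor. Two facts follow. The messenger covers the distance $R_i+R_{i+1}+O(1)$. And the frame in which we read $h$ turns by only $O(W)=o(\delta)$ relative to a parallel frame, since its angular velocity is $y\dot x$ up to sign.

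\subsection{The iteration}

Denote by a prime the values at the end of the $j$th round. Away from the visit to the first anchor, the Kepler motion of the planet is perturbed by a bounded force during a negligible time, by Lemma \ref{pair}. In that visit, the planet's velocity receives the kick $2\delta\lambda((1,0)+o(1))$ by \eqref{kick}, at a phase within $O(\delta)$ of the phase at the arrival. Hence
\begin{equation}\label{map}
\lambda'=\lambda(1-2\delta w_1+o(\delta)),\qquad h'=h+2\delta F(h,w)+o(\delta).
\end{equation}
Each $R_i$ increases by an amount comparable to $m\delta R$. By \eqref{speed}, the ratio $\delta v/\lambda$ varies by $o(\delta)$ during the flights and arrivals of a round. So the round lasts $(2R'/v')(1+o(\delta))$.

\smallskip
{\it The phase.} Let $\theta$ be the polar angle of the planet around the star, lifted continuously to ${\bf R}$, and put $\Phi=2R\lambda^3/v$ at arrivals. The planet's mean motion is $\lambda^3$, so
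\begin{equation}\label{phase}
\theta'-\theta=\Phi'(1+o(\delta)),\qquad \Phi'=\Phi(1-4\delta w_1+o(\delta)).
\end{equation}
Assume that, at the start of the round, $\theta$ varies over $X$ by less than $2\pi$, and $\Phi=\bar\Phi(1+o(\delta))$ for a constant $\bar\Phi$. This is true on the initial cube. Put $\bar\Phi'=\bar\Phi(1-4\delta c_j)$.

On the faces $w_1=c_j\pm\eta^2$, the quantity $\theta'-\theta-\bar\Phi'$ has opposite signs and is at least $\delta\eta^2\bar\Phi$ in absolute value. This number tends to infinity with $\lambda_0$. The condition $|w_1'-c_{j+1}|\le\eta^2$, near $w^{j+1}(h')$, defines an interval of polar angles whose ends depend continuously on $h'$. We restrict $\theta'$ to a lift of this interval on which $\theta'-\theta-\bar\Phi'=O(1)$. The first relation in \eqref{phase} then gives $\Phi'=\bar\Phi'(1+o(\delta))$. The new error does not involve the old one, so the errors do not accumulate.

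\smallskip
{\it The shape.} Let $\mathcal A$ be the derivative of the vector field of Lemma \ref{schedule} at $h^*$. By \eqref{map}, $P$ consecutive rounds change $h$ by
$$2\delta\big(\mathcal A(h-h^*)+O(\eta^2)\big).$$
For small $\eta$, the bound $|h_s|\le\eta$ is preserved, and $|h_u|$ increases on the faces $h_u=\pm\eta$. After every $P$ rounds we restrict $X$ to $|h_u|\le\eta$.

\smallskip
{\it The remaining bounds.} In $P$ rounds, $\lambda$ is multiplied by $1+2\delta P(\bar c+O(\eta^2))$. The ratio $u_i=M_is_i/(m\lambda)$ changes by $2\delta P(1-\bar cu_i+O(\eta^2))$, so it stays close to $1/\bar c$. The increments of the $R_i$ are comparable to each other, so $R_i\ge cR$. The sum $R$ grows geometrically, at a rate comparable to $m\delta$ per round. For small $m$ this gives $R\le C\lambda^{1/2}$, and it also makes $R^{-1}\log\lambda$ negligible. The durations $O(\delta R/\lambda)$ of the rounds have a finite and negligible sum $t^*$. So the bodies that start at rest barely move. All the bounds \eqref{bounds} persist.

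The sets $X$ are nonempty, compact, and nested. A point of their intersection yields a regularized solution on $[0,t^*)$. Its $i$th anchor tends to $\xi_i$, and its messenger stays near the sides, so its limit set is $\Lambda$.

\subsection{Absence of collisions}

It remains to show that this solution is a true one. Collisions can occur only in the scatterings.

\smallskip
{\it The planet.} Suppose that the messenger collides with the planet. Let $t_-$ and $t_+$ be the instants before and after the collision at which their relative position has length $|z|=c_0a$. Between them, $|z|$ changes at a rate at least $v/2$. By Lemma \ref{pair}, the perturbing force is $O(|z|a^{-3}+\delta^{-2})$. Since $z\wedge\dot z$ vanishes at the collision,
$$z\wedge\dot z=O\big((|z|^3a^{-3}+|z|^2\delta^{-2})/v\big).$$
It follows that $z$ turns by $O(\delta^2)$, and that $\dot z(t_-)$ and $\dot z(t_+)$ are antiparallel up to an angle $O(\delta^2)$.

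On the other hand, $y=O(W)$ at both instants. The messenger's bending in this visit, before $t_-$ and after $t_+$, is $O(\delta^2)$. So $y^-(t_-)=O(\delta^2)$, and $y^+(t_+)=O(\delta^2)$ because the next flight is completed. Thus the messenger's velocity makes an angle $o(\delta)$ with the $x$ axis at both instants. The planet's velocity is $\lambda(w+o(1))$. So the slopes of $\dot z(t_-)$ and $\dot z(t_+)$ are $-\delta w_2+o(\delta)$ and $\delta w_2+o(\delta)$. As $|w_2|\ge c$ by Lemma \ref{schedule}(i), we have a contradiction.

\smallskip
{\it The other anchors.} Here the deflection is exponentially close to $\pi$, and we argue with angular momenta about $o$. For a body of mass $m'$ this momentum is $m'\det(o,\q,\dot\q)$. Denote it by $L$ for the messenger and by $L_i$ for the $i$th anchor, $i\ge2$. The torque between two bodies is, up to sign, their attraction times the hyperbolic sine of the distance from $o$ to the geodesic through them.

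Call a {\it crossing} the instant of a flight at which the messenger passes the point of the side nearest to $o$. By Lemma \ref{bend}, $y^\pm=O(v^{-2})$ at a crossing. Hence, for a suitable orientation,
\begin{equation}\label{cross}
L=\mu v(\kappa_i+O(v^{-2})),
\end{equation}
where $\kappa_i$ is the hyperbolic sine of the distance from $o$ to the side. These numbers are positive if $k\ge3$ and zero if $k=2$.

Between the two crossings that surround a visit to the $i$th anchor, the torques of the other bodies on this anchor and on the messenger are bounded. At all other times the torque on the anchor is bounded. So the anchor takes up the change in $L$, with an error of the order of the elapsed time. Summing over the rounds, we obtain at crossings
\begin{equation}\label{Li}
L_2=1+{\rm negligible}\ \ (k=2),\qquad L_i=O(m\lambda)\ \ (k\ge3).
\end{equation}

Suppose that the messenger, at $\q$, collides with the $i$th anchor, at $\q'$. Let $d$ be their distance. Let $e,e'$ be the unit tangents, at $\q,\q'$, of the geodesic oriented from $\q'$ to $\q$, and let $\n$ be its unit normal, with $\det(\n,\q,e)=1$. Write
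$$\dot\q=pe+\alpha\n,\qquad\dot\q'=p'e'+\alpha'\n,\qquad g=\n\boxdot o.$$
Then
\begin{equation}\label{LL}
L/\mu=pg-\alpha\,(o\boxdot e),\qquad L_i/M_i=p'g-\alpha'(o\boxdot e').
\end{equation}

Consider the stretches before and after the collision on which $d\le2R_i/5$, with $R_i$ taken at the collision. There $|\dot d|=|p-p'|\ge v/2$ and $|p'|\le|\dot d|/100$. The other bodies cause accelerations smaller than $\epsilon=e^{-1.1R_i}$. From $\dot\n\boxdot\q=-\alpha$ and $\dot\n\boxdot\q'=-\alpha'$ we get
$$
\dot\alpha=p\,\frac{\alpha'-\alpha\cosh d}{\sinh d}+O(\epsilon),\qquad
\dot\alpha'=p'\,\frac{\alpha'\cosh d-\alpha}{\sinh d}+O(\epsilon),
$$
and therefore
$$
\frac{d}{dt}\big[(\alpha-\alpha')\sinh d\big]=(1-\cosh d)(p\alpha'+p'\alpha)+O(\epsilon\sinh d).
$$
The speeds are $O(d^{-1/2})$ near the collision, so the bracket vanishes there. Integrate the last two equations with $d$ as the variable. They show that $\alpha$ and $\alpha'$ have a common limit $\alpha_0$, which is the same before and after the collision because the momentum of the pair is continuous. With $\alpha_1=|\alpha_0|+\epsilon$, Gronwall's inequality gives
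$$
|\alpha-\alpha_0|+|\alpha'-\alpha_0|\le C\alpha_1d\ \ (d\le1),\qquad |\alpha|+|\alpha'|\le C\alpha_1e^{d/10}\ \ (d\ge1).
$$
For the second bound, note that $p/\dot d>0$, so the diagonal term in the equation for $\alpha$ is damping.

Since $\dot\n=\alpha\q+(\alpha'-\alpha\cosh d)e/\sinh d$, these bounds yield $|\dot g|\le C\alpha_1e^{R_i-d/2}$. Let $g_0$ be the value of $g$ at the collision, and put
$$\Theta=-\alpha_0\sinh R_i,\qquad Q=|\Theta|+v|g_0|+e^{-R_i/10}.$$
Then $|g-g_0|\le CQ\min(d,1)/v$ on both stretches.

At the two instants when $d=N\ell$, we have $p=\mp v(1+o(1))$ and $p'=o(1)v$, and both $o\boxdot e$ and $o\boxdot e'$ equal $(1+o(1))\sinh R_i$. So \eqref{LL} gives
\begin{equation}\label{rel}
L/\mu=\mp vg_0+\Theta+o(1)Q,\qquad L_i/M_i=\Theta+o(1)Q.
\end{equation}
The mutual torque is $\mu M_i|g|/\sinh^2d$. From these instants until $d=2R_i/5$, it changes the left sides of \eqref{rel} by $O(Q/N)$. From there to the crossings it is $O(\mu e^{R_i-2.9d})$, which is negligible, and so is the effect of the other bodies. Thus \eqref{rel} holds at the two crossings, up to negligible terms.

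Let $L^-$ and $L^+$ be the values of $L$ at these crossings. Up to a negligible term, $Q$ is at most $C(|L^-|+|L^+|)/\mu$. Hence
$$
\frac{L^-+L^+}{2\mu}-\frac{L_i}{M_i}=o(1)\,\frac{|L^-|+|L^+|}{\mu}+{\rm negligible}.
$$
If $k=2$, the ratios $L^\pm/\mu$ are negligible by \eqref{cross}, whereas $L_2$ is close to $1$ by \eqref{Li}. If $k\ge3$, the left side is $v(\kappa_{i-1}+\kappa_i)/2+o(1)v$ and the right side is $o(1)v$. Both cases are contradictory. So the solution has no collisions, and Theorem \ref{converse} is proved.\qed

\section{Appendix}

\subsection{Essential systems}

Let $X$ be a compact metric space. A system of pairs of disjoint closed sets $A_l^-,A_l^+\subset X$, $l=1,\dots,u$, called faces, is {\it essential} if every continuous map $G\colon X\to{\bf R}^u$ with $\pm G_l>0$ on $A_l^\pm$ has a zero. In particular, $X$ is then nonempty. The opposite faces of a cube form an essential system, by the Poincar\'e--Miranda theorem, \cite{Mir}. The notion and the following property are classical in dimension theory.

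\begin{lemma}\label{essential}
Let the system $A_l^\pm$ be essential in $X$. Let $B_l^\pm\supset A_l^\pm$ be closed, with $B_l^-\cap B_l^+=\emptyset$, and let $X'$ be a closed set that contains every point lying in none of the $B_l^\pm$. Then the system $B_l^\pm\cap X'$ is essential in $X'$.
\end{lemma}

\begin{proof}
Let $G$ be a map on $X'$ with the required signs. By Tietze's theorem, each $G_l$ extends to $B_l^+$ with positive values, to $B_l^-$ with negative values, and then to $X$. The extended map has a zero. This zero lies in none of the $B_l^\pm$, so it lies in $X'$.
\end{proof}

The restriction to $|g|\le g_0$ of Section 6.3 is the case in which one pair is enlarged to the sets $\{\pm g\ge g_0\}$ and the others are unchanged.

\subsection{Regularization}

Levi-Civita's method, \cite{LC}, applies to a binary collision in $\HH^2$. Use the variables $B,z$ of Section 6.2, with $z$ written as a complex number in an orthonormal frame. Let $p$ be the momentum conjugate to $z$, and let $P$ be the covariant momentum of $B$, which differs from the canonical one by an analytic multiple of $z\wedge p$. The kinetic energy of the pair is a quadratic form in $(P,p)$ with coefficients analytic in $z$. By invariance under rotations and reflections, its part quadratic in $p$ is a combination of $|p|^2$ and $(z\cdot p)^2$, with coefficients analytic in $|z|^2$.

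Put $z=\zeta^2$ and $p=\omega/(2\bar\zeta)$. Then $|z||p|^2$, $|z|p$, $\bar zp$, and $|z|\coth|z|$ are real analytic in $(\zeta,\omega)$. So is $|z|$ times the Hamiltonian. After the time change $dt=|z|\,d\tau$, the flow on an energy level extends analytically through $z=0$. The direction $z/|z|$ and the momentum $P$ are continuous at the collision.

In these variables, the equation $\ddot z=-z/|z|^3+f$, with Kepler energy $\mathcal E$, becomes
$$\zeta''=\tfrac12\mathcal E\zeta+\tfrac12|\zeta|^2\bar\zeta f,\qquad \mathcal E'=2\,{\rm Re}(\bar\zeta\,\bar\zeta'f).$$
A uniformly small $f$ therefore changes the motion by a uniformly small amount on bounded intervals of $\tau$, as used in Section 6.4.

\begin{thebibliography}{99}

\bibitem{Dia} F.~Diacu, On the singularities of the curved $n$-body problem, {\it Trans. Amer. Math. Soc.} {\bf 363} (2011), 2249--2264.

\bibitem{DPS} F.~Diacu, E.~P\'erez-Chavela, and M.~Santoprete, The $n$-body problem in spaces of constant curvature, arXiv:0807.1747.

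\bibitem{Ger1} J.~Gerver, The existence of pseudocollisions in the plane, {\it J. Differential Equations} {\bf 89} (1991), 1--68.

\bibitem{Ger2} J.~Gerver, Noncollision singularities: do four bodies suffice?, {\it Experiment. Math.} {\bf 12} (2003), 187--198.

\bibitem{GHX} J.~Gerver, G.~Huang, and J.~Xue, A new mechanism for noncollision singularities, arXiv:2202.08534.

\bibitem{Graf} G.~M.~Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, {\it Comm. Math. Phys.} {\bf 132} (1990), 73--101.

\bibitem{LC} T.~Levi-Civita, Sur la r\'egularisation du probl\`eme des trois corps, {\it Acta Math.} {\bf 42} (1920), 99--144.

\bibitem{MM} J.~Mather and R.~McGehee, Solutions of the collinear four body problem which become unbounded in finite time, {\it Lecture Notes in Physics} {\bf 38}, Springer, 1975, 573--597.

\bibitem{McG} R.~McGehee, Von Zeipel's theorem on singularities in celestial mechanics, {\it Exposition. Math.} {\bf 4} (1986), 335--345.

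\bibitem{Mir} C.~Miranda, Un'osservazione su un teorema di Brouwer, {\it Boll. Un. Mat. Ital.} (2) {\bf 3} (1940), 5--7.

\bibitem{Pai} P.~Painlev\'e, {\it Le\c cons sur la th\'eorie analytique des \'equations diff\'erentielles}, Hermann, Paris, 1897.

\bibitem{Qua} M.~Quaschner, A general improbability result for non-collision singularities as subsystems with at most four particles, arXiv:2609.00876.

\bibitem{Saa} D.~Saari, A global existence theorem for the four-body problem of Newtonian mechanics, {\it J. Differential Equations} {\bf 26} (1977), 80--111.

\bibitem{Waz} T.~Wa\.zewski, Sur un principe topologique de l'examen de l'allure asymptotique des int\'egrales des \'equations diff\'erentielles ordinaires, {\it Ann. Soc. Polon. Math.} {\bf 20} (1947), 279--313.

\bibitem{Xia} Z.~Xia, The existence of noncollision singularities in Newtonian systems, {\it Ann. of Math.} {\bf 135} (1992), 411--468.

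\bibitem{Xue} J.~Xue, Non-collision singularities in a planar 4-body problem, {\it Acta Math.} {\bf 224} (2020), 253--388.

\bibitem{Yaf} D.~Yafaev, Radiation conditions and scattering theory for $N$-particle Hamiltonians, {\it Comm. Math. Phys.} {\bf 154} (1993), 523--554.

\bibitem{Zei} H.~von Zeipel, Sur les singularit\'es du probl\`eme des $n$ corps, {\it Ark. Mat. Astron. Fys.} {\bf 4}, no.~32 (1908), 1--4.

\end{thebibliography}

\end{document}
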